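\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\taucl}{\tau^{\rm cl}}
\newcommand{\zcl}{z^{\rm cl}}
\newcommand{\tauint}{\tau_{\rm int}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}

\title{Exact Dynamical Exponent of the Loop Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the dynamical critical exponent of the single-cluster loop
algorithm of Evertz, Lana and Marcu at the Kosterlitz-Thouless point of
the F~model. On an $L\times L$ torus the exponential autocorrelation time
is proved to be $L^{1+o(1)}$ sweeps. Thus $z=1$ exactly, where simulations
had given $0.71(5)$. The main step holds on any graph, throughout the
disordered phase of the 6-vertex model: the autocorrelation time is at most
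a constant times the mean loop length. A lower bound comes from the
fluctuations of the sublattice energy. At the transition the two bounds
have the same exponent.
\\[2ex]
PACS numbers: 02.70.Tt, 05.10.Ln, 05.50.+q, 64.60.Ht
\end{abstract}

\section*{Introduction}

Most of what is known about the speed of cluster algorithms \cite{SW,Wolff}
at a critical point comes from measurements. Li and Sokal \cite{LiSokal}
proved that the specific heat is a lower bound for the Swendsen-Wang
autocorrelation time (see also \cite{SalasSokalAT}). Fixing a dynamical
exponent requires a matching upper bound as well, and it must hold for all
observables.

For {\em vertex models} the standard cluster method is the loop algorithm of
Evertz, Lana and Marcu \cite{ELM,EM}. They measured $z=0.71(5)$ at the
transition of the F~model, and this value has been quoted since
\cite{Review,WeigelJanke}. The rigorous work that we know of concerns other
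Markov chains. Cai, Liu and Lu \cite{CLL} gave a polynomial-time
approximation scheme for part of the disordered phase of the 6-vertex model.
Chen and Liu \cite{ChenLiu} recently covered the whole phase, as an
application of counting common bases of two matroids (see also
\cite{OpenAI}). Polynomial mixing has also been shown for loop-type updates
of $XY$ models \cite{RT} and of Heisenberg models on star-like graphs
\cite{TSC}. None of these results determines a dynamical exponent.

In this paper we compute $z$ for the original algorithm of \cite{ELM},
with no change to its update rule.

The F~model lives on an $L\times L$ square lattice with periodic boundary
conditions; we take $L$ even. Each of the $N=2L^2$ bonds carries an arrow,
and two arrows enter every vertex. In the usual numbering \cite{ELM},
vertices 1 and 2 have arrows running right and up, or left and down.
Vertices 3 and 4 have arrows running right and down, or left and up. These
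four have weight $e^{-K}$. At vertices 5 and 6 the two incoming arrows face
each other, and the weight is $1$. The transition is at $K_c=\ln 2$.

Let $\taucl$ be the exponential autocorrelation time counted in cluster
flips, $\chi$ the mean number of bonds in the flipped cluster, and
$\tau=\taucl\chi/N$ the autocorrelation time in sweeps. The exponents of
$\tau$, $\taucl$ and $\chi$ as powers of $L$ are called $z$, $\zcl$ and $c$.
We first prove that, for $0\le K\le K_c$ and with the freezing parameter
chosen optimally as in \cite{ELM},
\begin{equation}\label{sandwich}
 \frac{e^{2K}}{16}\,\frac{\Var M}{L^2}-1\;\le\;\tau\;\le\;\frac{5}{2w_*}\,\chi\;.
\end{equation}
Here $M$ is the difference of the two sublattice energies, and $w_*>0$
depends only on $K$. The upper bound is the main new ingredient, and we
derive it on an arbitrary graph. We then evaluate both sides at $K_c$, using
static exponents of the four-state Potts model that were established
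recently \cite{Q4}. The outcome is
\begin{equation}\label{main}
 \tau=L^{1+o(1)},\qquad \taucl=L^{2+o(1)},\qquad \chi=L^{1+o(1)}
 \qquad (K=K_c,\ L\to\infty).
\end{equation}
The integrated autocorrelation time of $M$ is also $L^{1+o(1)}$ sweeps.
At the end we say what the method leaves open.

\section*{The Loop Algorithm}

Consider a finite graph with $N$ bonds, in which four half-bonds
(``legs'') meet at each vertex. A {\em break-up} of a vertex is one of the
three ways of grouping its legs into two pairs. We call the pairs
{\em strands}. An arrow pattern {\em fits} a break-up if each strand has one
incoming and one outgoing leg. Each of the six allowed patterns fits exactly
two break-ups.

Let $W_i>0$ be the Boltzmann weight of the two patterns at $v$ that do not
fit break-up $i$. It may depend on $v$. Put
\begin{equation}\label{w}
 w_v(i)=1-\frac{2W_i}{W_1+W_2+W_3}\;,\qquad i=1,2,3 .
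\end{equation}
These numbers add up to one. We assume that they are non-negative, which
describes the disordered phase together with its boundary. The weight of a
pattern is proportional to the sum of $w_v$ over the two break-ups that it
fits. Hence the Boltzmann distribution of the arrows $\sigma$ is a marginal
of the joint distribution
\begin{equation}\label{joint}
 \rho(\sigma,p)\;\propto\;\prod_v w_v(p_v)\;{\bf 1}[\sigma\mbox{ fits }p_v]
\end{equation}
of arrows and break-ups $p=(p_v)$. Brackets $\av{\cdot}$ and variances refer
to $\rho$ unless stated otherwise.

The break-ups divide the bonds into a set $\Gamma=\Gamma(p)$ of $\nu(p)$
loops. A loop $\gamma$ is an alternating cycle of $|\gamma|$ bonds and
$|\gamma|$ strands. The loop through bond $k$ is $\gamma_k$. Given $p$, the
loops are oriented independently and uniformly, so the marginal of $p$ is
\begin{equation}\label{mu}
 \mu(p)\;\propto\;2^{\nu(p)}\prod_v w_v(p_v)\;.
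\end{equation}

One step of the algorithm draws $p$ given $\sigma$, which can be done
independently at each vertex. It then picks a bond $k$ uniformly and reverses
the arrows on $\gamma_k$. The result is denoted by $\sigma^k$. In particular
$\chi=N^{-1}\sum_k\av{|\gamma_k|}$.

On the square lattice there are two corner break-ups, ul--lr and ll--ur, and
a straight one. For the F~model, eq.~(\ref{w}) gives
\begin{equation}\label{wF}
 w(\mbox{ul--lr})=w(\mbox{ll--ur})=\frac{e^K}{2+e^K}\;,\qquad
 w(\mbox{straight})=\frac{2-e^K}{2+e^K}\;.
\end{equation}
A vertex 5 or 6 therefore takes either corner break-up with probability
$\frac12$. Any other vertex takes its one possible corner break-up with
probability $\frac12e^K$, and is otherwise crossed in a straight line. This is
the algorithm of \cite{ELM} at $r=r_{\rm opt}=\frac12$, the straight break-up
being what is called freezing there.

We shall often vary the break-up at one vertex $v$ while holding all others
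fixed. The rest of the graph then joins the four legs of $v$ by two
{\em external paths}, which contain $x_v\ge1$ and $y_v\ge1$ bonds. One
break-up of $v$ closes each path on itself. We call it the {\em splitting}
break-up, and write $w_0$ for its weight and $p^0$ for the resulting
configuration. The other two break-ups, with weights $w_\pm$ and
configurations $p^\pm$, merge the paths into one loop. Let $m_v=1$ in the
split case and $m_v=2$ in the merged cases. Then
\begin{equation}\label{local}
 m_v\,2^{\nu(p)},\ x_v\mbox{ and }y_v\mbox{ do not depend on }p_v\,,
 \qquad
 \mu(p^\pm)=\frac{w_\pm}{2w_0}\,\mu(p^0)\;.
\end{equation}
Our only further assumption is that, for some $w_*>0$,
\begin{equation}\label{cond}
 w_*\le w_0\le 1-w_*
\end{equation}
at every $v$, whenever the break-ups at the other vertices have positive
weight.

Inside the disordered phase, (\ref{cond}) holds with
$w_*=\min_{v,i}w_v(i)$. For the F~model with $0\le K<K_c$ this gives
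$w_*=(2-e^K)/(2+e^K)$. At $K_c$ the straight break-up has weight zero, but
it is never the splitting one. To see this, take a ground state, which consists
of vertices 5 and 6 only and exists because $L$ is even. It fits all corner
break-ups, so each external path joins an outgoing leg of $v$ to an incoming
one. In a ground state such legs are never opposite. Hence $w_*=\frac12$ at
$K_c$.

Let $T$ be the transition matrix of the algorithm. It is self-adjoint, since
$(\sigma,p)\mapsto(\sigma^k,p)$ is an involution that preserves $\rho$. Let
$\lambda_*$ be the largest modulus of its eigenvalues on functions of mean
zero. Then $\taucl=-1/\ln\lambda_*$, so that
\begin{equation}\label{taudef}
 \frac1{1-\lambda_*}-1\;\le\;\taucl\;\le\;\frac1{1-\lambda_*}\;.
\end{equation}

For given $p$, describe the orientation of each loop by a sign
$\epsilon_\gamma$. Any real observable $f(\sigma)$ has an expansion
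\begin{equation}\label{fourier}
 f=\sum_{S\subset\Gamma}\hat f_p(S)\prod_{\gamma\in S}\epsilon_\gamma\;.
\end{equation}
Let $\|S\|$ be the number of bonds on the loops of $S$. Exactly $\|S\|$ of the
$N$ choices of $k$ change the sign of the term $S$. Therefore
\begin{equation}\label{form}
 \av{f\,Tf}=\av{f^2}-\frac2N\,\cE(f)\;,\qquad
 \cE(f)=\Big\langle\sum_S\|S\|\,\hat f_p(S)^2\Big\rangle\;.
\end{equation}

\section*{An Inequality for Break-ups}

In this section all functions depend on $p$ only, and $p$ ranges over the
configurations of positive weight. For such a function let
\[
 D_vg=g-\sum_i w_v(i)\,g\big|_{p_v=i}\;.
\]
With respect to the product measure $\prod_vw_v$, the $D_v$ are commuting
orthogonal projections. We shall show that {\em every function $g(p)$
satisfies}
\begin{equation}\label{BL}
 \Var g\;\le\;\frac12\sum_v
 \av{m_v\,\frac{(x_v+y_v)^2}{x_vy_v}\,(D_vg)^2}\;.
\end{equation}

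The scheme of the proof is the Bochner method \cite{BE,BCDP}, in the dual form
that leads to inequalities of Brascamp-Lieb type \cite{BrascampLieb}. Chen and
Liu \cite{ChenLiu} apply the Bochner method to a different chain, in which the
constraints are softened. The idea of looking at configurations with two pairs
of defects was suggested by the work \cite{OpenAI} on matroids. No result of
these papers is needed below.

Define the auxiliary operator
\begin{equation}\label{L}
 \cL\psi=\sum_v m_v(x_v+y_v)\,D_v\psi\;.
\end{equation}
By (\ref{local}), the weight $\mu(p)\,m_v(x_v+y_v)$ depends on $p_v$ only
through the factor $w_v(p_v)$. It follows that
\begin{equation}\label{sym}
 \av{g\,\cL\psi}=\sum_v\av{m_v(x_v+y_v)\,D_vg\;D_v\psi}\;.
\end{equation}
Thus $\cL$ is self-adjoint with respect to $\mu$, and only constants are
annihilated by it.

Fix $\psi$. Give both strands $s$ at a vertex $v$ the value $h_s=D_v\psi$, and
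write $h(\beta)=\sum_{s\in\beta}h_s$ for any loop or part of a loop $\beta$.
The factor $m_v(x_v+y_v)$ is the sum, over the two strands at $v$, of the
length of the loop containing the strand. Hence
\begin{equation}\label{Lloops}
 \cL\psi=\sum_{\gamma\in\Gamma}|\gamma|\,h(\gamma)\;.
\end{equation}

We now compare $(\cL\psi)^2$ with a sum over configurations with defects. Put
an arrow on each leg separately. A bond or a strand is {\em regular} if one of
its two legs points into its vertex and the other points out. A bond is a
{\em source} if both of its halves point into their vertices. A strand is a
{\em sink} if both of its legs point into the vertex. For bonds $k\ne k'$ and
strands $s\ne t$, let $I(k,k';s,t)$ count the arrow assignments in which $k,k'$
are sources, $s,t$ are sinks, and everything else is regular.

Sources and sinks must alternate along a loop, and if there are any they fix
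all of its arrows. A loop without defects has two orientations. So
\begin{equation}\label{I}
 2^{-\nu}I(k,k';s,t)=
 \begin{cases}
  \frac14 & \gamma_k\ne\gamma_{k'}\mbox{, and each contains one of }s,t,\\[.5ex]
  \frac12 & \gamma_k=\gamma_{k'}\mbox{, and }s,t
            \mbox{ lie on different arcs between }k,k',\\[.5ex]
  0 & \mbox{otherwise.}
 \end{cases}
\end{equation}
Consider the following sum over ordered pairs:
\begin{equation}\label{Q}
 Q=\sum_{k\ne k'}\;\sum_{s\ne t}2^{-\nu}I(k,k';s,t)\,h_sh_t\;.
\end{equation}

{\em First we group the terms of $Q$ by loops.} Denote by $\beta,\beta'$ the
two arcs into which $k$ and $k'$ cut a common loop. Then (\ref{I}) gives
\[
 2Q=\sum_{\gamma\ne\gamma'}|\gamma||\gamma'|\,h(\gamma)h(\gamma')
   +\sum_\gamma\;\sum_{k\ne k'\in\gamma}2\,h(\beta)h(\beta')\;.
\]
We have $2h(\beta)h(\beta')\le(h(\beta)+h(\beta'))^2=h(\gamma)^2$, and $\gamma$
contains fewer than $|\gamma|^2$ pairs $k\ne k'$. With (\ref{Lloops}) we
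obtain, for every $p$,
\begin{equation}\label{Qupper}
 2Q\le(\cL\psi)^2\;.
\end{equation}

{\em Next we group the terms of $Q$ by vertices.} The terms with $s$ at $u$
and $t$ at $v\ne u$ add up to $2^{-\nu}J_{uv}\,D_u\psi\,D_v\psi$, where
\[
 J_{uv}=\sum_{k\ne k'}\;\sum_{s\,{\rm at}\,u}\;\sum_{t\,{\rm at}\,v}I(k,k';s,t)\;.
\]
A vertex has one sink and one regular strand precisely when three of its legs
point inwards. This is true {\em whatever its break-up is}. So $J_{uv}$ counts
the assignments with two sources, with three incoming legs at each of $u$ and
$v$, and with all other bonds and all strands at other vertices regular. In
particular it depends on neither $p_u$ nor $p_v$.

The factor $2^{-\nu}$ cancels the loop weight in (\ref{mu}). With the other
break-ups fixed, the sum over $p_u$ and $p_v$ is thus a scalar product with
respect to $w_uw_v$. Since $D_u$ and $D_v$ are commuting projections,
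\begin{equation}\label{offdiag}
 \av{2^{-\nu}J_{uv}\,D_u\psi\,D_v\psi}=\av{2^{-\nu}J_{uv}\,(D_uD_v\psi)^2}\ge0\;.
\end{equation}

In the remaining terms, $s$ and $t$ are the two strands of one vertex $v$, in
either order. Here $I$ is non-zero exactly when $k$ and $k'$ lie on different
external paths of $v$. There are $2x_vy_v$ such ordered pairs, and for each of
them $2^{-\nu}I=m_v/4$. These terms add up to $m_vx_vy_v(D_v\psi)^2$. Combining
this with (\ref{Qupper}) and (\ref{offdiag}), we find
\begin{equation}\label{bochner}
 \sum_v\av{m_vx_vy_v\,(D_v\psi)^2}\;\le\;\av{Q}\;\le\;\frac12\av{(\cL\psi)^2}\;.
\end{equation}

Given $g$, choose $\psi$ with $\cL\psi=g-\av g$. By (\ref{sym}) and the
Cauchy-Schwarz inequality,
\[
 (\Var g)^2=\av{g\,\cL\psi}^2\le
 \sum_v\av{m_v\frac{(x_v+y_v)^2}{x_vy_v}(D_vg)^2}\;
 \sum_v\av{m_vx_vy_v(D_v\psi)^2}\;.
\]
By (\ref{bochner}) the last factor is at most $\frac12\Var g$. This proves
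(\ref{BL}).

\section*{Performance}

\subsubsection*{Upper bound}

{\em On any graph, under condition (\ref{cond}), every eigenvalue $\lambda$ of
$T$ on functions of mean zero satisfies}
\begin{equation}\label{spectrum}
 -1+\frac{2w_*}{5N}\;\le\;\lambda\;\le\;1-\frac{2w_*}{N}\;.
\end{equation}
By (\ref{taudef}) this gives $\taucl\le5N/(2w_*)$, which is the upper bound in
(\ref{sandwich}).

To prove (\ref{spectrum}) we compare arrows and break-ups on their joint
space, as Ullrich \cite{Ullrich} did for the Swendsen-Wang algorithm. Let $f$
be an observable, and let $g(p)=\hat f_p(\emptyset)$ be its average over the
orientations of the loops. Then
\begin{equation}\label{vardec}
 \Var f=\Big\langle\sum_{S\ne\emptyset}\hat f_p(S)^2\Big\rangle+\Var g
 \;\le\;\cE(f)+\Var g\;.
\end{equation}

Fix $v$ and the break-ups elsewhere. Let $\gamma,\gamma'$ be the two loops of
$p^0$ through $v$, with signs $\epsilon,\epsilon'$. Arrows that fit $p^+$ or
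$p^-$ orient both external paths, and so they fit $p^0$. Conversely, arrows
that fit $p^0$ fit exactly one of $p^\pm$, and reversing one of the two loops
exchanges the two cases. We may therefore label $p^\pm$ so that they
correspond to $\epsilon'=\pm\epsilon$. Inserting this in (\ref{fourier}) gives
\begin{equation}\label{gpm}
 g(p^\pm)=g(p^0)\pm\hat f_{p^0}(\{\gamma,\gamma'\})\;.
\end{equation}

The average of $(D_vg)^2$ with weights $w_v$ is the variance of $g$ over the
three break-ups. It is at most the mean square distance from $g(p^0)$, which is
$(1-w_0)\hat f_{p^0}(\{\gamma,\gamma'\})^2$. By (\ref{local}), for each of the
three break-ups $m_v\mu(p)=\mu(p^0)\,w_v(p_v)/w_0$. Together they contribute
to the sum in (\ref{BL}) at most
\[
 \mu(p^0)\;\frac{1-w_0}{w_0}\;
 \frac{(|\gamma|+|\gamma'|)^2}{|\gamma||\gamma'|}\;
 \hat f_{p^0}(\{\gamma,\gamma'\})^2\;.
\]

Now sum over $v$ and over the other break-ups. In a given configuration, a pair
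of distinct loops occurs once for each vertex at which the two meet. There are
at most $\min(|\gamma|,|\gamma'|)$ such vertices, and
\begin{equation}\label{contacts}
 \min(|\gamma|,|\gamma'|)\,\frac{(|\gamma|+|\gamma'|)^2}{|\gamma||\gamma'|}
 \;\le\;2\,(|\gamma|+|\gamma'|)=2\,\|\{\gamma,\gamma'\}\|\;.
\end{equation}
So the denominator in (\ref{BL}) absorbs the number of contacts. What is left is
the weight with which the single-cluster algorithm selects the two loops. We
conclude that $\Var g\le(w_*^{-1}-1)\,\cE(f)$, and by (\ref{vardec})
\begin{equation}\label{poincare}
 \Var f\le w_*^{-1}\,\cE(f)\;.
\end{equation}
In view of (\ref{form}), this is the right-hand inequality in (\ref{spectrum}).

We must also exclude eigenvalues close to $-1$. Put
$B=\langle\sum_{S\ne\Gamma}\hat f_p(S)^2\rangle$. From (\ref{form}),
\begin{equation}\label{neg}
 \av{f\,(1+T)f}=\frac2N\Big\langle\sum_S(N-\|S\|)\hat f_p(S)^2\Big\rangle
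 \ge\frac{2B}N\;.
\end{equation}
It remains to bound the top coefficient $\hat f_p(\Gamma)$ in terms of $B$. Take
any one vertex $v$ and fix the other break-ups. Let $\Gamma_0$ be the set of
loops that avoid $v$. In the expansion for $p^0$, write the coefficient of
$\prod_{\gamma\in\Gamma_0}\epsilon_\gamma$ as
$A_0+A_1\epsilon+A_2\epsilon'+A_3\epsilon\epsilon'$. The top coefficient of
$p^0$ is $A_3$. That of $p^\pm$ is $A_1\pm A_2$, and
$\hat f_{p^\pm}(\Gamma_0)=A_0\pm A_3$. Using (\ref{local}) and
$A_3^2\le2A_0^2+2(A_0\pm A_3)^2$, we get
\begin{align*}
 \sum_\pm\mu(p^\pm)(A_1\pm A_2)^2&\le\frac{1-w_0}{w_0}\,\mu(p^0)\,(A_1^2+A_2^2)\;,\\
 \mu(p^0)\,A_3^2&\le2\mu(p^0)\,A_0^2
   +\frac{4w_0}{1-w_0}\sum_\pm\mu(p^\pm)(A_0\pm A_3)^2\;.
\end{align*}
The right-hand sides consist of distinct terms of $B$, with prefactors at most
$4/w_*$. Summing over the other break-ups gives
$\langle\hat f_p(\Gamma)^2\rangle\le4B/w_*$, hence $\av{f^2}\le5B/w_*$. With
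(\ref{neg}), this completes the proof of (\ref{spectrum}).

\subsubsection*{Lower bound}

We return to the F~model, with $0\le K\le K_c$. Colour the plaquettes black and
white like a checkerboard. Let $\eta_v=1$ if the lower-left and upper-right
plaquettes at $v$ are black, and $\eta_v=-1$ otherwise. Define
\begin{equation}\label{M}
 M=\sum_v\eta_v\,\theta_v\;,\qquad
 \theta_v=\begin{cases}\phantom{-}1&\mbox{vertices 1, 2}\\
                       -1&\mbox{vertices 3, 4}\\
                       \phantom{-}0&\mbox{vertices 5, 6.}\end{cases}
\end{equation}
In the height representation, $M$ is the energy of the white sublattice minus
that of the black one. The simulations of \cite{ELM} already pointed to the
sublattice energies as carriers of the slowest mode.

We adapt the argument of Li and Sokal \cite{LiSokal} to an update that flips
one cluster only. Let $\xi_v$ equal $\eta_v$, $-\eta_v$ or $0$ according to
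whether $p_v$ is ul--lr, ll--ur or straight, and let $F=\sum_v\xi_v$. The
break-up probabilities give
\begin{equation}\label{f}
 f:=\av{F\,|\,\sigma}=\tfrac12e^KM\;.
\end{equation}
Thus $f=F-\sum_v\zeta_v$, with $\zeta_v=\xi_v-\av{\xi_v\,|\,\sigma}$. Given
$\sigma$, the $\zeta_v$ are independent, with mean zero and variance at most one.

Fix the starting bond $k$. Let $Y(\sigma,p)$ be the sum of $\zeta_v$ over the
vertices visited by $\gamma_k$, each counted once. Flipping $\gamma_k$ changes
neither $F$ nor the $\zeta_v$ at other vertices. Therefore
\begin{equation}\label{df}
 f(\sigma^k)-f(\sigma)=Y(\sigma,p)-Y(\sigma^k,p)\;.
\end{equation}

Follow the loop from $k$ in the direction of the arrows. Whether it reaches
$v$, and which vertices it visits before it first does so, is decided without
looking at $p_v$. In $\av{Y^2}$ each cross term $\zeta_u\zeta_v$ therefore
vanishes when we average over the break-up of the vertex that is reached later.
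For the same reason each diagonal term is at most the probability of a visit.
Hence $\av{Y^2}\le\av{|\gamma_k|}$. The two terms on the right of (\ref{df})
have the same distribution, so
\begin{equation}\label{dirM}
 \av{f\,(1-T)f}=\frac1{2N}\sum_k\av{\big(f(\sigma^k)-f(\sigma)\big)^2}\le2\chi\;.
\end{equation}

Let $\bar\lambda$ be the normalized autocorrelation of $M$ after one step. By
(\ref{f}) and (\ref{dirM}),
\begin{equation}\label{lag1}
 \frac1{1-\bar\lambda}\;\ge\;\frac{e^{2K}\Var M}{8\chi}\;.
\end{equation}
Since $\lambda_*\ge\bar\lambda$ and $\chi\le N$, eq.~(\ref{taudef}) now yields
the lower bound in (\ref{sandwich}).

The integrated autocorrelation time of $M$, in cluster flips, is the average
of $(1-\lambda)^{-1}-\frac12$ over the spectral measure of $M$. That measure
has mean $\bar\lambda$. By convexity the average is at least
$(1-\bar\lambda)^{-1}-\frac12$, and by (\ref{spectrum}) it is at most
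$N/(2w_*)$. So $\tauint(M)$, measured in sweeps, also obeys both bounds in
(\ref{sandwich}).

\subsubsection*{The transition point}

At $K_c$ we have $e^K=2$ and $w_*=\frac12$, and (\ref{sandwich}) reads
\begin{equation}\label{sandwichKc}
 \frac{\Var M}{4L^2}-1\;\le\;\tau\;\le\;5\chi\;.
\end{equation}
It is enough to show that
\begin{equation}\label{static}
 \chi\le L^{1+o(1)}\;,\qquad \Var M\ge L^{3-o(1)}\;.
\end{equation}

For this we use the correspondence with the random-cluster model \cite{BKW}.
The black plaquettes are the sites of a tilted square lattice, with one edge
through each vertex $v$. In its own coordinates this lattice is
${\mathbb Z}^2$ modulo the periods $(L/2,\pm L/2)$. The white plaquettes form
the dual lattice. Call the edge through $v$ {\em open} if $\xi_v=1$, that is,
if the break-up leaves the two black plaquettes joined. Otherwise the dual edge
is open. If $\omega$ is the set of open edges, then $F=2|\omega|-L^2$.

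The loops are the boundary curves of the thickened clusters of $\omega$. Euler's
formula gives
\[
 \nu=2\kappa(\omega)+|\omega|-\tfrac12L^2-2G(\omega)\;,
\]
where $\kappa$ is the number of clusters and $G\in\{0,1\}$ is their total genus.
Let $\phi(\omega)\propto2^{|\omega|}4^{\kappa(\omega)}$ be the critical
random-cluster measure with $q=4$ on this torus. Then $\mu\propto4^{-G}\phi$,
and so
\begin{equation}\label{compare}
 \tfrac14\,\phi\le\mu\le4\,\phi\;.
\end{equation}

Write $\Lambda_n(x)=x+[-n,n]^2$ and $\Lambda_n=\Lambda_n(0)$. For
$n<L/4-1$ such a box fits into the torus. We use the FKG inequality, the domain
Markov property and the comparison between boundary conditions
\cite{Grimmett}. We also use three known facts about the critical $q=4$ model
on ${\mathbb Z}^2$. Constants $b,C>0$ are independent of $n$, of $L$ and of the
boundary conditions; $C$ may change from line to line.

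\begin{enumerate}
\item[(i)] {\em Circuits} \cite{DST}. For large $n$ and any boundary condition
on $\Lambda_{4n}$, the annulus $\Lambda_{2n}\setminus\Lambda_n$ contains an open
circuit around $\Lambda_n$ with probability at least $b$. The same holds for an
open dual circuit.

\item[(ii)] {\em Mixing} \cite[Sec.~1.3.1]{DST}. For any boundary condition on
$\Lambda_{2n}$, an event that depends only on the edges of $\Lambda_n$ has at
most $C$ times its infinite-volume probability.

\item[(iii)] {\em Exponents} \cite[Theorem~1.2]{Q4}. Let $\pi_2(n)$ be the
infinite-volume probability that an open path joins $0$ to $\partial\Lambda_n$
and an open dual path joins $(\frac12,\frac12)$ to the outside of $\Lambda_n$.
Let $\Delta(n)$ be the probability that a given edge at the origin is open in
$\Lambda_n$ with wired boundary conditions, minus the same probability with free
ones. Then
\[
 \pi_2(n)=n^{-1/2+o(1)}\;,\qquad \Delta(n)=n^{-1/2+o(1)}\;.
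\]
\end{enumerate}

{\em The mean loop length.} Each bond borders one black and one white
plaquette. Along a loop, successive black plaquettes are equal or joined by an
open edge. Successive white ones are equal or joined by an open dual edge.

Suppose that $k$ and $k'$ lie on one loop, and that their black plaquettes
$x,x'$ are at distance $d\ge10$ in the maximum norm. Put
$n=\lfloor d/10\rfloor$. Up to a lattice symmetry, the event defining
$\pi_2(n)$ then occurs both in $\Lambda_n(x)$ and in $\Lambda_n(x')$. The boxes
$\Lambda_{2n}(x)$ and $\Lambda_{2n}(x')$ are disjoint, and they fit into the
torus because $d\le L/2$. Applying (ii) in each box, and then (\ref{compare}),
we get $\mu(k'\in\gamma_k)\le C\pi_2(n)^2$. For a given $k$ there are at most
$32d$ bonds $k'$ at distance $d$. Hence, by (iii),
\[
 \chi\le C+C\sum_{d=10}^{L/2}d\;\pi_2(\lfloor d/10\rfloor)^2\le L^{1+o(1)}\;.
\]

{\em The variance.} Now let $n=\lfloor L/20\rfloor$, and let $X$ be the number
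of open edges in $\Lambda_n$. Let $H$ and $H^*$ be the two circuit events in
(i). Both have $\phi$-probability at least $b$.

On $H$, condition on the outermost open circuit in the annulus and on
everything outside it. The measure inside is that of a wired domain contained
in $\Lambda_{2n}$. If an edge of $\Lambda_n$ has an endpoint $x$, this domain
lies in $\Lambda_{3n}(x)$. The edge is therefore at least as likely to be open as
in $\Lambda_{3n}(x)$ with wired boundary conditions. On $H^*$ the outermost dual
circuit encloses a free domain, and the edge is at most as likely to be open as
in $\Lambda_{3n}(x)$ with free boundary conditions. Summing over the more than
$n^2$ edges of $\Lambda_n$, we obtain
\[
 \av{X\,|\,H}_\phi-\av{X\,|\,H^*}_\phi\ge n^2\,\Delta(3n)\;.
\]
By the Cauchy-Schwarz inequality, each of these conditional means differs from
$\av X_\phi$ by at most $(b^{-1}\Var_\phi X)^{1/2}$. By the FKG inequality, $X$
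and $|\omega|-X$ have non-negative covariance. Thus
\[
 \Var\nolimits_\phi|\omega|\;\ge\;\Var\nolimits_\phi X
 \;\ge\;\tfrac14\,b\,n^4\Delta(3n)^2=L^{3+o(1)}\;.
\]

A variance is the minimum of the mean square distance from a constant, so
(\ref{compare}) gives $\Var F\ge\frac14\Var_\phi F=\Var_\phi|\omega|$. At $K_c$,
eq.~(\ref{f}) says that $M=\av{F\,|\,\sigma}$. Finally, the conditional variance
of $F$ given $\sigma$ is at most $L^2$. Hence
\[
 \Var M\ge\Var F-L^2\ge L^{3-o(1)}\;.
\]

This establishes (\ref{static}). By (\ref{sandwichKc}), each of $\tau$,
$\tauint(M)$ and $\chi$ is $L^{1+o(1)}$, and then $\taucl=\tau N/\chi=L^{2+o(1)}$.
The proof of (\ref{main}) is complete.

\begin{table}[tb]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & $z$ & $\zcl$ & $c$\\ \hline
fit for $L\le256$ \cite{ELM} & $0.71(5)$ & $1.65(5)$ & $1.060(2)$\\
exact & $1$ & $2$ & $1$\\ \hline
\end{tabular}
\caption{Exponents of the loop algorithm at $K_c$. The fitted $\zcl$ is
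obtained from the other two entries as $z+2-c$.}\label{tab}
\end{table}

Table \ref{tab} compares the exact exponents with the measured ones. The
measured $z$ is too small, and we can offer a heuristic reason. The specific
heat of the four-state Potts model is expected to grow like $L(\ln L)^{-3/2}$
\cite{SalasSokalLog}. The local exponent of this function is $1-3/(2\ln L)$,
which is still only $0.73$ at $L=256$. Our proof does not resolve such
logarithms.

\section*{Generalizations and Outlook}

The estimate (\ref{spectrum}) uses neither planarity nor translation
invariance. It applies to the 6-vertex version of the algorithm \cite{EM} on
every graph of degree four, for all weights inside the disordered phase. It says
that the relaxation time is $O(N)$ cluster flips. By (\ref{main}), no smaller
power of $N$ can follow from condition (\ref{cond}).

It also controls equilibration. For fixed weights, every allowed configuration
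has probability at least $e^{-CN}$. From an arbitrary start,
$O(N(N+\ln\varepsilon^{-1}))$ flips therefore bring the distribution within
$\varepsilon$ of equilibrium in total variation. Quantum spin systems are covered
when their world-line weights are of the form considered here. In that case,
however, $w_*$ goes to zero with the Trotter step, and we make no claim about
continuous time.

The two sides of (\ref{sandwich}) agree at $K_c$ because $\pi_2$ and $\Delta$
have the same exponent at $q=4$. We do not expect them to agree for $K<K_c$.
There our upper bound gives $z\le c$, and at $K_c/2$ this is far above the
measured $z=0.19(2)$ \cite{ELM}. The exponent inside the massless phase remains
open. So does that of the multi-cluster algorithm, since (\ref{contacts}) relies
on loops being selected in proportion to their length. For $K>K_c$ one of the
weights (\ref{wF}) is negative, and the argument does not apply.

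\section*{Conclusions}

We have proved that, in the disordered phase of the 6-vertex model on any
graph, the single-cluster loop algorithm relaxes within a number of sweeps
proportional to its mean loop length. At the Kosterlitz-Thouless point of the
F~model this bound also holds, and the difference of the sublattice energies
saturates it up to a factor $L^{o(1)}$. The dynamical critical exponent there is
exactly $z=1$.

\begin{thebibliography}{99}

\bibitem{SW} R.H.~Swendsen and J.-S.~Wang, Phys.\ Rev.\ Lett.\ 58 (1987) 86.

\bibitem{Wolff} U.~Wolff, Phys.\ Rev.\ Lett.\ 62 (1989) 361.

\bibitem{LiSokal} X.-J.~Li and A.D.~Sokal, Phys.\ Rev.\ Lett.\ 63 (1989) 827.

\bibitem{SalasSokalAT} J.~Salas and A.D.~Sokal, J.\ Stat.\ Phys.\ 85 (1996) 297;
hep-lat/9511022.

\bibitem{ELM} H.G.~Evertz, G.~Lana and M.~Marcu, {\em Cluster algorithm for
vertex models}, Phys.\ Rev.\ Lett.\ 70 (1993) 875; cond-mat/9211006.

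\bibitem{EM} H.G.~Evertz and M.~Marcu, {\em Vertex models and quantum spin
systems: a nonlocal approach}, cond-mat/9305019.

\bibitem{Review} H.G.~Evertz, {\em The loop algorithm}, Adv.\ Phys.\ 52 (2003) 1;
cond-mat/9707221.

\bibitem{WeigelJanke} M.~Weigel and W.~Janke, {\em The square-lattice F model
revisited: a loop-cluster update scaling study}, cond-mat/0501222.

\bibitem{CLL} J.-Y.~Cai, T.~Liu and P.~Lu, {\em Approximability of the
six-vertex model}, Proc.\ SODA 2019.

\bibitem{ChenLiu} X.~Chen and K.~Liu, {\em An FPRAS for counting common bases of
two matroids}, arXiv:2610.06724, in particular Corollary C.16.

\bibitem{OpenAI} OpenAI, {\em Approximate counting of common bases of two
matroids}, preprint (September 2026), github.com/openai/math.

\bibitem{RT} C.~Rayudu and J.~Takahashi, {\em Fast mixing of operator-loop
path-integral quantum Monte Carlo for stoquastic XY Hamiltonians},
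arXiv:2509.21683.

\bibitem{TSC} J.~Takahashi, S.~Slezak and E.~Crosson, {\em Rapidly mixing loop
representation quantum Monte Carlo for Heisenberg models on star-like bipartite
graphs}, arXiv:2411.01452.

\bibitem{Q4} H.-B.~Chen, H.~Duminil-Copin, T.~He, F.~Jacopin, D.~Krachun,
I.~Manolescu and J.~Xia, {\em Critical exponents for planar random-cluster model
with cluster-weight $q=4$}, arXiv:2605.30030.

\bibitem{BE} D.~Bakry and M.~\'Emery, in {\em S\'eminaire de Probabilit\'es XIX},
Lecture Notes in Math.\ 1123 (1985) 177.

\bibitem{BCDP} A.-S.~Boudou, P.~Caputo, P.~Dai~Pra and G.~Posta, J.\ Funct.\
Anal.\ 232 (2006) 222.

\bibitem{BrascampLieb} H.J.~Brascamp and E.H.~Lieb, J.\ Funct.\ Anal.\ 22 (1976)
366.

\bibitem{Ullrich} M.~Ullrich, SIAM J.\ Discrete Math.\ 28 (2014) 37.

\bibitem{BKW} R.J.~Baxter, S.B.~Kelland and F.Y.~Wu, J.\ Phys.\ A 9 (1976) 397.

\bibitem{Grimmett} G.~Grimmett, {\em The Random-Cluster Model} (Springer, 2006).

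\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion, Commun.\ Math.\
Phys.\ 349 (2017) 47; arXiv:1505.04159.

\bibitem{SalasSokalLog} J.~Salas and A.D.~Sokal, J.\ Stat.\ Phys.\ 88 (1997) 567.

\end{thebibliography}
\end{document}
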